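\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\nn}{\mathbf n}
\renewcommand{\Im}{\operatorname{Im}}

\title{Pure point generalized spectrum characterizes ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spectral type of the operator $\Delta^{-1}[\nabla\cdot(K\nabla u)]$, where $K$ is a constant symmetric tensor. The domain $\Omega\subset\R^d$, $d\ge2$, is bounded, has a smooth connected boundary, and is convex if $d=2$. It is classical that in an ellipsoid the eigenfunctions are complete for every $K$. Our main result is the converse: in any other domain, the absolutely continuous spectrum contains an interval for a nonempty open set of tensors. If the boundary is analytic, this set is also dense. The result holds for Dirichlet and for Neumann boundary conditions.

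We show that one attracting closed characteristic produces absolutely continuous spectrum, and that every domain other than an ellipsoid has such a characteristic for some tensor. In the plane, the second statement proves a conjecture of Genin, Khesin and Tabachnikov on the circle maps associated with an oval.
\end{abstract}

\noindent\textbf{Key words.} Second order PDEs, generalized eigenvalues, continuous spectrum, preconditioning, Poincar\'e problem, billiards.

\noindent\textbf{AMS subject classifications.} 35P05, 47A10, 37C83, 65F08.

\section{Introduction}
As a set, the spectrum of a second order operator preconditioned by the Laplacian does not depend on the shape of the domain. Gergelits, Nielsen and Strako\v s \cite{GNS,NS} proved in two dimensions that, for a continuous symmetric tensor, it is the smallest interval containing all pointwise eigenvalues of the tensor. Pultarov\'a \cite{Pul} obtained this formula for diagonal tensors in three dimensions. The formula does not tell how much of the interval is accounted for by solutions of the generalized eigenvalue problem
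\begin{equation}\label{eq:eigen}
\nabla\cdot(K\nabla u)=\lambda\Delta u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
The question of eigenvalues versus continuous spectrum was recently raised again in \cite{BNS}.

Our purpose is to show that, already for constant tensors, the answer depends on the domain in a rigid way. Let $K$ be a real symmetric $d\times d$ matrix. Using complex valued functions, define $\cL,\cA:H^1_0(\Omega)\to H^{-1}(\Omega)$ by
\begin{equation}\label{eq:LA}
\langle\cL u,v\rangle=\int_\Omega\nabla u\cdot\nabla\bar v,\qquad
\langle\cA u,v\rangle=\int_\Omega K\nabla u\cdot\nabla\bar v .
\end{equation}
The preconditioned operator
\[
\cT=\cL^{-1}\cA:H^1_0(\Omega)\to H^1_0(\Omega)
\]
is bounded and self-adjoint in the inner product $(u,v)_{\cL}=\langle\cL u,v\rangle$. We prove the following dichotomy.

\begin{theorem}[Spectral type of the preconditioned operator]\label{th:main}
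Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with a connected $C^\infty$ boundary. If $d=2$, assume that $\Omega$ is convex.
\begin{enumerate}
\item[(a)] If $\Omega$ is an ellipsoid, then for every $K$ the operator $\cT$ has an orthonormal basis of polynomial eigenfunctions.
\item[(b)] If $\Omega$ is not an ellipsoid, then there is a nonempty open set $\cU$ of symmetric matrices such that, for every $K\in\cU$, the absolutely continuous spectrum of $\cT$ contains an interval. In particular, the solutions of \eqref{eq:eigen} are not complete.
\item[(c)] If, in (b), the boundary is real analytic, then $\cU$ can be taken open and dense.
\end{enumerate}
\end{theorem}

Replacing $K$ by $I+tK$, $t\neq0$, does not change the spectral type. Hence (b) occurs for positive definite tensors arbitrarily close to the identity. For $d\ge3$ neither convexity nor symmetry is assumed.

Part (a) is known. For constant $K$, \eqref{eq:eigen} is a version of the Poincar\'e--Sobolev problem for rotating and stratified fluids, and the polynomial eigenfunctions go back to Denchev \cite{Den} and Aleksandryan \cite{Ale}; see also \cite{BR,CL,CV}. Continuous spectrum has been found in particular domains, for instance by Ralston \cite{Ral} in the plane and by Troitskaya \cite{Tro} in three-dimensional domains with edges. Its relation to attractors of the ray dynamics was established for operators on closed manifolds in \cite{CS,CdV}, and for planar domains by Dyatlov, Wang and Zworski \cite{DWZ}. These three papers assume a global hypothesis on the rays. In three dimensions, attracting closed rays have been observed numerically in special containers \cite{PMD,FL}. Parts (b) and (c) make no assumption on the rays, and they apply to each domain rather than to a generic one.

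The planar case of our argument also settles a geometric question. For an oval, that is, a smooth closed strictly convex curve, the chords parallel to a direction $e$ define an involution $\iota_e$ of the curve.

\begin{theorem}\label{th:GKT}
If $\iota_{e_1}\circ\iota_{e_2}$ is conjugate to a rotation for all pairs of directions $e_1,e_2$, then the oval is an ellipse.
\end{theorem}

This was conjectured by Genin, Khesin and Tabachnikov \cite{GKT}. It is restated as Conjecture~1 in \cite{Tab}, where the centrally symmetric case is proved.

The motivation in \cite{GNS} comes from the conjugate gradient method, whose convergence is governed by spectral distribution functions. In these terms, all distribution functions of $\cT$ in an ellipsoid are pure jump functions. In any other domain covered by Theorem~\ref{th:main}, and for $K\in\cU$, some smooth right-hand side has a distribution function with a nonzero absolutely continuous part.

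Section~\ref{sec:aux} reduces the spectral question to the existence of an attracting closed ray. Such rays are found for planar domains in section~\ref{sec:plane}, and in higher dimensions, by a different method, in section~\ref{sec:high}. Section~\ref{sec:proof} completes the proof of Theorem~\ref{th:main}. Neumann conditions are treated in section~\ref{sec:neumann}, and section~\ref{sec:open} lists open problems. Two computations are deferred to the appendices.

\section{Auxiliary results}\label{sec:aux}

\subsection{Closed rays}
Let $Q$ be a real invertible symmetric matrix, write $Q(\xi)=\xi\cdot Q\xi$, and let $\nn$ be the outer unit normal. A \emph{closed ray} of $Q$ consists of points $x_0,\dots,x_m=x_0$ of $\partial\Omega$ and covectors $\xi_0,\dots,\xi_m=\mu\xi_0$, with $\mu>0$, such that
\begin{equation}\label{eq:ray}
Q(\xi_j)=0,\qquad x_{j+1}-x_j=t_jQ\xi_j\ \ (t_j>0),\qquad \xi_{j+1}-\xi_j\parallel\nn(x_{j+1}).
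\end{equation}
The open chords are required to lie in $\Omega$ and to be transversal to $\partial\Omega$ at both ends. We call $\mu$ the \emph{multiplier}. By \eqref{eq:ray}, a reflection changes $\nn\cdot Q\xi$ into its negative. Closed rays are invariant under affine changes of variables and under multiplication of $Q$ by a nonzero constant.

Let $p_0$ be the restriction of $\xi_0$ to $T_{x_0}\partial\Omega$. Following nearby rays through $m$ reflections gives a homogeneous symplectic map $\Phi$ near $(x_0,p_0)\in T^*\partial\Omega$, with $\Phi(x_0,p_0)=(x_0,\mu p_0)$. It induces a contact map $\varphi$ of the cosphere bundle $S^*\partial\Omega$ with a fixed point; cf.\ \cite{KT}. At that point $d\varphi$ multiplies a contact form by $1/\mu$. Therefore
\begin{equation}\label{eq:pair}
\text{one eigenvalue of $d\varphi$ is $1/\mu$, and the others are permuted by } z\mapsto 1/(\mu\bar z).
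\end{equation}
The ray is \emph{attracting} if all eigenvalues lie in the open unit disc. Then $\mu>1$, and the ray persists under small changes of $Q$. Reversing a closed ray replaces $\mu$ and the eigenvalues by their inverses.

\subsection{A nonzero flux gives absolutely continuous spectrum}
Put $Q=K-\lambda I$ and $P=\nabla\cdot Q\nabla$, so that $(\lambda-\cT)u=\cL^{-1}Pu$.

\begin{lemma}\label{lem:flux}
Assume that for every $\lambda$ in an open interval there are $g\in C^\infty(\overline\Omega)$, functions $u_N\in H_0^1(\Omega)$, positive numbers $h_N\to0$ and a constant $C$ such that
\[
\|u_N\|_{H^1}\le Ch_N^{-1/2},\qquad \|Pu_N-g\|_{H^{-1}}\le Ch_N^{1/2},\qquad
\lim_{N\to\infty}\Im\int_\Omega g\bar u_N\ne0 .
\]
Then this interval lies in the absolutely continuous spectrum of $\cT$.
\end{lemma}

\begin{proof}
Let $\Pi(\cdot)$ be the spectral resolution of $\cT$ and $\{g_i\}$ an orthonormal basis of $H^d(\Omega)$. The embedding $H^d(\Omega)\subset L^2(\Omega)$ is Hilbert--Schmidt, so $\nu=\sum_i\|\Pi(\cdot)\cL^{-1}g_i\|_{\cL}^2$ is a finite measure. If the assertion fails, $\nu$ is singular on a subinterval. Then $\nu([\lambda-h,\lambda+h])=o(h)$ at some point $\lambda$ of it.

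Take the corresponding $g$, and put $f=\cL^{-1}g$ and $\Pi_h=\Pi([\lambda-h,\lambda+h])$. The spectral measure of $f$ is at most $\|g\|_{H^d}^2\nu$. Hence $\|\Pi_hf\|_{\cL}=o(h^{1/2})$, and summation over dyadic intervals shows that $f_h=(\lambda-\cT)^{-1}(I-\Pi_h)f$ has norm $o(h^{-1/2})$. With $h=h_N$,
\[
\int_\Omega g\bar u_N=(\Pi_hf,u_N)_{\cL}+(f_h,f)_{\cL}+(f_h,\cL^{-1}(Pu_N-g))_{\cL}.
\]
The middle term is real and the other two tend to zero, a contradiction.
\end{proof}

\subsection{An attracting closed ray carries a nonzero flux}
We use the standard calculus of Fourier integral operators associated with canonical graphs, Egorov's theorem and the sharp G\aa rding inequality \cite[sections 18.1 and 25.3]{Hor}. The use of an adapted Sobolev norm in Step~2 is borrowed from the theory of Ruelle resonances \cite{FRS}; see also \cite{DWZ}.

\begin{lemma}\label{lem:ac}
If $K-\lambda_0I$ has an attracting closed ray, then a neighborhood of $\lambda_0$ lies in the absolutely continuous spectrum of $\cT$.
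\end{lemma}

\begin{proof}
Since the ray persists, it suffices to verify the assumption of Lemma~\ref{lem:flux} at one $\lambda$ for which $Q$ has an attracting closed ray. We take its minimal period $m$. Choose small neighborhoods $\mathcal W\Subset\mathcal W'$ of the fixed point such that $\varphi$ is a contraction on $\overline{\mathcal W'}$ in a suitable metric and $\varphi(\overline{\mathcal W'})\subset\mathcal W$. Let $\chi$ be a pseudodifferential operator of order zero on $\partial\Omega$, microsupported in $\mathcal W'$, microlocally equal to the identity on $\mathcal W$, and with principal symbol between $0$ and $1$.

\emph{Step 1: geometrical optics.}
Choose linear coordinates $(t,x')$ with the $j$th chord along the $t$-axis. Near $\xi_j$ the cone $Q(\xi)=0$ is a graph $\xi_t=h(\xi')$, so the Fourier multiplier $e^{ith(D')}$ produces exact solutions of $Pu=0$. By transversality, their restrictions to $\partial\Omega$ near $x_j$ and near $x_{j+1}$ are given by elliptic Fourier integral operators of order zero. Invert the first restriction microlocally and cut off away from the chord. For data microlocalized near the start of the chord, this gives an operator $E_j$ with the following properties, modulo smoothing operators:
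\begin{itemize}
\item $E_j$ is bounded from $H^s(\partial\Omega)$ to $H^s(\Omega)$ for $s=0,1$, and $PE_j=0$ on $\overline\Omega$;
\item the trace of $E_jv$ is $v+F_jv$, where $F_j$ is a Fourier integral operator of order zero associated with the passage along the chord;
\item at either end, $\nn\cdot Q\nabla E_jv$ is obtained from the trace by a pseudodifferential operator with principal symbol $i\,\nn\cdot Q\xi$.
\end{itemize}
Let $\Lambda$ be self-adjoint with principal symbol $|\nn\cdot Q\xi|$, which is the same for an incoming ray and its reflection. Green's formula shows that, microlocally,
\begin{equation}\label{eq:green}
F_j^*\Lambda F_j=\Lambda\quad\text{modulo operators of order zero.}
\end{equation}
Let $\rho$ be a real smooth function equal to $1$ near the starting points and to $0$ near the end points of the first chords of the rays issued from $\mathcal W'$. Define
\[
U=(-1)^mF_{m-1}\cdots F_0\chi,\qquad E=\sum_{j=0}^{m-1}(-1)^jE_jF_{j-1}\cdots F_0\chi,\qquad G=\rho E_0\chi .
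\]
The operator $(1-\chi)U$ is smoothing. Hence $Ev$ and $Gv-GUv$ both have the trace $\chi v-Uv$, modulo smoothing operators. We change $E$ by a smoothing operator so that the two traces agree exactly. Then $PE$ is smoothing, and $PG$ is bounded from $L^2(\partial\Omega)$ to $H^{-1}(\Omega)$.

\emph{Step 2: iterates of $U$.}
The iterates of $\varphi$ converge exponentially, with all derivatives. Thus $\varpi=\lim_n\mu^{-n}|p|\circ\Phi^n$ is smooth, positive and homogeneous of degree one over $\mathcal W'$, and $\varpi\circ\Phi=\mu\varpi$. Equip $H^s(\partial\Omega)$ with the norm $\|v\|_s=\|B_sv\|_{L^2}$, where $B_s$ is invertible and elliptic, with principal symbol $|\nn\cdot Q\xi|^{1/2}\varpi^{s-1/2}$ over $\mathcal W'$. By \eqref{eq:green} and Egorov's theorem, the principal symbol of $U^*B_s^*B_sU$ is at most $\mu^{2s-1}$ times that of $B_s^*B_s$. The sharp G\aa rding inequality gives
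\begin{equation}\label{eq:LY}
\|Uv\|_s^2\le\mu^{2s-1}\|v\|_s^2+C\|v\|_{s-1/2}^2 .
\end{equation}
In particular, the essential spectral radius of $U$ on $H^{-1/2}$ is at most $\mu^{-1}$. So there is a closed subspace $X\subset H^{-1/2}$ of finite codimension on which $\|U^nv\|_{-1/2}\le C\mu^{-3n/4}\|v\|_{-1/2}$. Applying \eqref{eq:LY} successively with $s=0,\frac12,1$, we obtain
\begin{equation}\label{eq:growth}
\|U^nv\|_s\le C\mu^{n(s-1/2)}\|v\|_s,\qquad v\in X\cap H^s,\quad s=0,\tfrac12,1 .
\end{equation}

\emph{Step 3: the approximate solutions.}
For a smooth $v_0\in X$ put $v_n=U^nv_0$ and
\[
u_N=\sum_{n<N}Ev_n-Gv_0+Gv_N,\qquad g=\sum_{n\ge0}PEv_n-PGv_0 .
\]
The traces cancel, so $u_N\in H^1_0(\Omega)$. By \eqref{eq:growth}, $g$ is smooth, and the two bounds of Lemma~\ref{lem:flux} hold with $h_N=\mu^{-N}$. Moreover, $u_N$ converges in $L^2(\Omega)$ to $u=\sum_nEv_n-Gv_0$. It remains to choose $v_0$ with $\Im\int g\bar u\neq0$.

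\emph{Step 4: the flux.}
In local coordinates take $v_0=a(x)e^{i\tau p_0\cdot x}$ with $\tau\to\infty$. Here $a$ is normalized in $L^2$ and belongs to a fixed space of smooth functions of dimension $1+\operatorname{codim}X$. For each $\tau$ we can choose $a$ so that $v_0\in X$. We take the common support so small that, on it, $(x,p_0)$ lies over $\mathcal W$ and $\varpi(x,p_0)$ varies by a factor less than $\mu$.

Put $w=E_0\chi v_0$. In $L^2(\Omega)$ we have $u=O(1)$ and $g=-[P,\rho]w+O(1)$. The function $[P,\rho]w$ has norm $O(\tau)$. Up to $O(\tau^{-\infty})$, it is concentrated in phase space on the interior of the first chords of the rays issued from the points $(x,\tau p_0)$. Every later part of these rays is disjoint from that set: it either follows a different chord of the closed ray, or it has a larger value of $\varpi$. Thus the pairings of $[P,\rho]w$ with $Ev_0-w$, and with $Ev_n$ for fixed $n\ge1$, are $O(\tau^{-\infty})$. By \eqref{eq:growth} they are also $O(\tau\mu^{-n/2})$ uniformly in $n$, so their sum is $o(\tau)$. Therefore
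\[
\Im\int_\Omega g\bar u=-\Im\int_\Omega(1-\rho)\bar w\,[P,\rho]w+o(\tau)
=\int_\Omega\nabla(1-\rho)^2\cdot\Im(\bar w\,Q\nabla w)+o(\tau).
\]
By the divergence theorem and \eqref{eq:green}, the last integral is $(\Lambda v_0,v_0)_{L^2}+O(1)$. This is bounded below by a positive multiple of $\tau$.
\end{proof}

\section{Planar domains}\label{sec:plane}
Let $d=2$. An inscribed parallelogram whose open sides lie in the convex domain $\Omega$ and have directions $e_1,e_2$ is a closed ray of $Q(\xi)=2(\xi\cdot e_1)(\xi\cdot e_2)$. Here $\varphi$ is the return map on $\partial\Omega$, and its derivative is $1/\mu$. If $\mu\ne1$, one of the two orientations is attracting.

\begin{theorem}\label{th:plane}
Let $\Omega\subset\R^2$ be a bounded convex domain with a $C^\infty$ boundary. If all these parallelograms have $\mu=1$, then $\Omega$ is an ellipse.
\end{theorem}

Theorem~\ref{th:GKT} follows at once. Indeed, if $\iota_{e_1}\circ\iota_{e_2}$ is conjugate to a rotation and has an orbit of period two, then its square is the identity, and so $\mu=1$.

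In the rest of this section we assume the hypothesis of Theorem~\ref{th:plane}. Call a direction \emph{regular} if both supporting lines of that direction touch $\partial\Omega$ at points of positive curvature. The regular directions form an open set, which is nonempty by Sard's theorem. The segment joining the two points of contact is the associated \emph{diameter}.

\subsection{Parallelograms come in families with fixed directions}
The families in the next lemma, and the symmetry in part (ii), are also the starting point in \cite{GKT,Tab}.

\begin{lemma}\label{lem:family}
Choose affine coordinates $(X,Y)$ in which a given regular direction is horizontal and its diameter is vertical.
\begin{enumerate}
\item[(i)] For small $\ell$, the two horizontal chords of length $\ell$ lie over the same interval of the $X$-axis.
\item[(ii)] If all directions are regular, then the diameter associated with the vertical direction is horizontal.
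\end{enumerate}
\end{lemma}

\begin{proof}
The chords have end points $(X_i,Y_i)$ and $(X_i+\ell,Y_i)$, $i=1,2$, and they span a parallelogram. Put $k=(X_2-X_1)/(Y_2-Y_1)$ and $\alpha_i=\dot X_i-k\dot Y_i$, where the dot means $d/d\ell$. By transversality, $\alpha_i\neq0,-1$. Following a nearby ray around the parallelogram multiplies its displacement by
\[
\frac{\alpha_1+1}{\alpha_1}\cdot\frac{\alpha_2}{\alpha_2+1}.
\]
Hence $\mu=1$ gives $0=\alpha_2-\alpha_1=(Y_2-Y_1)\dot k$. Since $k\to0$ as $\ell\to0$, we get $k=0$, which is (i). In case (ii) this holds up to the maximal length $\ell$. In that limit the vertical sides become the tangents at the ends of the longest horizontal chord.
\end{proof}

\subsection{Opposite curvatures satisfy a differential equation}
On a component of the regular set, let $x_\pm$ be the two points of contact. Let $\nu$ be the outer normal at $x_+$, scaled so that $\nu\cdot(x_+-x_-)=1$. Choose the parameter $\sigma$ such that $\det(\nu,\nu')=1$, and let $\nu^\perp$ be $\nu$ rotated by $\pi/2$. Then
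\[
x_+'=\nu^\perp/a,\qquad x_-'=-\nu^\perp/b,
\]
where $a,b>0$ are the curvatures at $x_\pm$ multiplied by $|\nu|^3$. Differentiating the normalization twice gives
\begin{equation}\label{eq:hill}
\nu'\cdot(x_+-x_-)=0,\qquad \nu''=-\kappa\nu,\qquad \kappa=1/a+1/b .
\end{equation}
In Appendix~\ref{app:A} we deduce from Lemma~\ref{lem:family}(i) that
\begin{equation}\label{eq:jets}
a'+b'=0,\qquad \mathcal E(a)+\mathcal E(b)=0,\qquad\text{where }\ 
\mathcal E(a)=aa'a''+\tfrac32a^2a'''+\tfrac92(\kappa a^3)' .
\end{equation}
By the first equation, $a=a_0(1+\delta)$, $b=a_0(1-\delta)$ and $\kappa=\kappa_0/(1-\delta^2)$, with positive constants $a_0,\kappa_0$ and $|\delta|<1$. The second becomes $2\delta'\delta''+6\delta\delta'''+9(\kappa(1+3\delta^2))'=0$. Integrating, we find a constant $c_0$ such that
\begin{equation}\label{eq:ode}
3\delta\delta''-\delta'^2+\frac{18\kappa_0\delta^2}{1-\delta^2}=-c_0 .
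\end{equation}

\begin{lemma}\label{lem:ode}
All directions are regular, and wherever $\delta\ne0$,
\begin{equation}\label{eq:first}
\delta'^2=\Psi(\delta),\qquad \Psi(\delta)=c_0-18\kappa_0\sum_{j\ge1}\frac{\delta^{2j}}{3j-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, $Z=\delta'^2-\Psi(\delta)$ satisfies $3\delta Z'=2\delta'Z$. Thus $Z=C|\delta|^{2/3}$ on each interval on which $\delta\neq0$. There \eqref{eq:ode} reads $3\delta\delta''=C|\delta|^{2/3}+O(\delta^2)$. Hence $C=0$ if the interval ends at a zero of $\delta$ inside the component. If there is no such zero, there is only one interval. In both cases $\Psi(\delta)$ is bounded below on the component.

Since $\Psi\to-\infty$ as $|\delta|\to1$, both curvatures stay away from zero. The component is therefore closed, and it contains all directions. Finally, a half-turn of $\nu$ interchanges $a$ and $b$, so $\delta$ has zeros and $C=0$ throughout.
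\end{proof}

\subsection{Main result -- planar domains}
\begin{proof}[Proof of Theorem~\ref{th:plane}]
Define $\sigma^*$ by $\nu(\sigma^*)=\rho\,\nu'(\sigma)$ with $\rho>0$. By \eqref{eq:hill} and Lemma~\ref{lem:family}(ii), $\nu'(\sigma^*)$ is parallel to $\nu(\sigma)$. Differentiating the definition, we conclude that $\rho$ is constant and $d\sigma^*/d\sigma=\rho^2\kappa(\sigma)$. Since $\nu(\sigma^{**})=-\nu(\sigma)$, the map $\sigma\mapsto\sigma^{**}$ is a translation. Hence
\begin{equation}\label{eq:radon}
\rho^4\kappa(\sigma)\kappa(\sigma^*)=1 .
\end{equation}

Suppose that $M=\max|\delta|>0$, and let $\delta(\sigma)=0$. Then $\kappa$ is minimal at $\sigma$, so it is maximal at $\sigma^*$. Thus $|\delta(\sigma^*)|=M$ and $(d\sigma^*/d\sigma)^2=1-M^2$ at this point. By \eqref{eq:ode}, $\delta'(\sigma)^2=c_0$. Taking two logarithmic derivatives of \eqref{eq:radon} now gives $(\delta\delta'')(\sigma^*)=-c_0$. Equations \eqref{eq:ode} and \eqref{eq:first} at $\sigma^*$ then yield, respectively,
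\[
c_0=9\kappa_0\sum_{j\ge1}M^{2j},\qquad c_0=9\kappa_0\sum_{j\ge1}\frac{2}{3j-1}M^{2j}.
\]
These are incompatible. Hence $\delta\equiv0$, so $x_++x_-$ and $\kappa$ are constant. By \eqref{eq:hill}, $\nu$ traces an ellipse centered at the origin, and so does $x_+-x_-=-\nu'^\perp$.
\end{proof}

\section{Domains in three and more dimensions}\label{sec:high}
Let $d\ge3$. Near a boundary point with positive principal curvatures there are affine coordinates $(x,y)\in\R^{d-1}\times\R$ in which
\[
\Omega=\{y>f(x)\},\qquad f(x)=|x|^2+C(x)+O(|x|^4),
\]
with a cubic form $C$. We call the point \emph{nonquadric} if $C$ is not divisible by $|x|^2$. Equivalently, the Fubini--Pick cubic form does not vanish there.

\begin{theorem}\label{th:high}
Let $Q_0$ be an indefinite symmetric matrix whose kernel is spanned by the normal at a nonquadric point. Then there are invertible symmetric matrices $Q$, arbitrarily close to $Q_0$, that have an attracting closed ray.
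\end{theorem}

We first construct closed rays in small caps around the point which attract as soon as $\mu\ne1$. We then prove $\mu\neq1$ for a model surface, and transfer this to $f$.

Write covectors as $(k,\eta)$, so that $Q_0(k,\eta)=A(k)$ with $A$ invertible and indefinite. After a small perturbation, $A$ has simple eigenvalues. Split $x=(x',x'')$, where the $x'$-plane is spanned by the eigenvectors of the largest and the smallest eigenvalue. Identify this plane with $\mathbb C$ through $z=x_1+ix_2$, and put $w=\bar z$. After a rotation and multiplication of $A$ by a positive constant,
\begin{equation}\label{eq:A}
A(k)=2(k\cdot e_1)(k\cdot e_2)+\sum_{j=3}^{d-1}a_jk_j^2,\qquad e_1=ie^{-i\psi/4},\quad e_2=ie^{i\psi/4},
\end{equation}
where $0<\psi<2\pi$. The extreme eigenvalues are $\cos\frac\psi2\pm1$, so $a_j=\cos\frac\psi2+\cos\phi_j$ with $0<\phi_j<\pi$. By further arbitrarily small perturbations of $A$ we arrange, in this order, that
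\begin{enumerate}
\item[(G1)] the coefficient of $z^3$ in $C(x',0)$ is not zero;
\item[(G2)] $\omega=e^{i\psi}$ is a primitive $q$th root of unity, where $q$ is a large prime;
\item[(G3)] the $2(d-3)$ numbers $e^{\pm2iq\phi_j}$ are distinct, and hence not real.
\end{enumerate}
Condition (G1) holds for a dense set of planes. Otherwise $C$ would vanish, by analyticity, on the whole complex cone $x\cdot x=0$, and it would be divisible by $|x|^2$.

\subsection{Small caps contain closed rays}
The dilation $(x,y)\mapsto(rx,r^2y)$ replaces $f$ by $f_r(x)=r^{-2}f(rx)$. On the surface $y=f_r(x)$ we consider
\[
Q(k,\eta)=A_\beta(k)+\varepsilon\eta^2,
\]
where $A_\beta$ is \eqref{eq:A} with $\psi+\beta$ in place of $\psi$. In the original coordinates this form is proportional to $A_\beta(k)+r^2\varepsilon\eta^2$, which is close to $Q_0$ for small parameters. A Taylor coefficient of $f$ of degree $n\ge3$ is given the \emph{weight} $n-2$.

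\begin{lemma}\label{lem:cap}
Assume (G2) and (G3). There is a polynomial $b=b(f)$ of weight two in the Taylor coefficients of $f$ with the following property. Suppose that $b\ne0$, and fix an angle $\theta$ outside a finite set independent of $f$. Then for small $r>0$ and
\begin{equation}\label{eq:eps}
\varepsilon=-4br^2\sin\tfrac\psi2,\qquad \beta=-2br^2+O(r^3),
\end{equation}
there is a closed ray with $2q$ chords, whose first vertex tends to $(x',x'')=(e^{i\theta},0)$ as $r\to0$. If $\mu\ne1$, this ray or its reverse is attracting. Moreover, $\mu\sim1+\sum_k\mu_kr^k$, where $\mu_k=\mu_k(f,\theta)$ is a polynomial of weight $k$ in $1/b$ and the Taylor coefficients of $f$.
\end{lemma}

\begin{proof}
\emph{Step 1: one chord.}
We write $f$ for $f_r$, and $p_i=p\cdot e_i$, $f_i=\nabla f\cdot e_i$ for $i=1,2$. A covector $(k,\eta)$ restricts to $p=k+\eta\nabla f$ on the surface. For a chord nearly parallel to $e_1$, write $(k,\eta)=(\tilde k,\sigma)/\gamma$ with $\tilde k=\gamma p-\sigma\nabla f$, and determine $\gamma,\sigma$ from
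\begin{equation}\label{eq:null}
\tilde k\cdot e_2=1,\qquad A_\beta(\tilde k)+\varepsilon\sigma^2=0 .
\end{equation}
Put $N=p_2f_1-p_1f_2$ and $J=\det(x',p')$. At zero parameters and $x''=p''=0$ we have $N=2J\sin\frac\psi2$. If $J\ne0$, then $\gamma=f_1/N$, $\sigma=p_1/N$ is a nondegenerate solution of \eqref{eq:null}, and we continue it by the implicit function theorem.

Let $D=A_\beta\tilde k$. By Taylor's formula and \eqref{eq:null}, the other end $(\hat x,\hat p)$ of the chord is given by
\begin{equation}\label{eq:chord}
\begin{gathered}
\hat x=x+\ell D,\qquad \ell=\frac{\varepsilon\sigma-D\cdot\nabla f}{h},\qquad
h=\int_0^1(1-t)\,D\cdot\nabla^2f(x+t\ell D)D\,dt,\\
\hat p=p-\frac{p\cdot D}{h}\int_0^1\nabla^2f(x+t\ell D)D\,dt .
\end{gathered}
\end{equation}
These formulas do not contain $1/\gamma$. They define a smooth homogeneous symplectic map near $\{x''=p''=0,\ J\neq0\}$. Its Taylor coefficients in $(r,\beta,\varepsilon,x'',p'')$ are polynomials in $x'$, $p'$, $1/J$ and the Taylor coefficients of $f$. At zero parameters it reflects $x'$ and $p'$ in the line $e_1^\perp$. Chords nearly parallel to $e_2$ are treated by interchanging the indices. Let $B$ be the composition of the two chord maps, the one along $e_1$ first. At zero parameters, $B$ rotates $(x',p')$ by $\psi$.

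\emph{Step 2: the transversal variables.}
Introduce $v_j\in\R^2$, $j\ge3$, by writing the $j$th components of $x$ and $p$ as $v_j\cdot x'$ and $v_j\cdot p'$. At zero parameters, the linearization of \eqref{eq:ray} at $v=0$ is
\[
\hat v_j\cdot k'=v_j\cdot k',\qquad \hat v_j\cdot(x'+tAk')=v_j\cdot(x'+ta_jk').
\]
For a chord along $e_1$ this gives
\[
\hat v_j=M_1v_j=v_j-2\Bigl(v_j\cdot e_1-\frac{a_j}{\sin(\psi/2)}\,v_j\cdot ie_1\Bigr)e_1 .
\]
Let $\Sigma$ be the reflection interchanging $e_1$ and $e_2$. Then $B$ acts on $v_j$ by $(\Sigma M_1)^2$. The constant matrix $\Sigma M_1$ has determinant $1$ and trace $2\cos\phi_j$. Hence $B^q$ fixes $\{v=0\}$ pointwise, and its derivative $M$ in the variables $v$ has the eigenvalues listed in (G3).

\emph{Step 3: the reduced map.}
Write $x'=Re^{i\theta}$ and $p'=p_R\,dR+J\,d\theta$, and identify the cosphere bundle with $\{J=1\}$. Since $I-M$ is invertible, solving order by order gives a unique formal $B^q$-invariant graph $v=V(\theta,R,p_R)$, where $V$ is a power series in the parameters without constant term. By uniqueness it is also $B$-invariant. The restriction of $B^q$ to this graph is a formal contact map close to the identity. We compute its leading terms.

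Let first $\beta=\varepsilon=0$, and suppose that the restriction is $\mathrm{id}+r^kX_k+O(r^{k+1})$ with $k=1$ or $k=2$. The contact vector field $X_k$ is a trigonometric polynomial in $\theta$. Its degree is bounded independently of $q$. Indeed, this is true for the second order jet of each chord map, and the bound does not grow with the number of factors, because the unperturbed chord maps act on $\theta$ by reflections and, to first order, on $v$ by constant matrices. As $B$ commutes with $B^q$, the field $X_k$ is invariant under rotation by $\psi$. For large $q$ it is therefore invariant under all rotations.

Since $y$ is conserved when $\varepsilon=0$, the field $X_k$ preserves $R$. Its Hamiltonian is thus $J$ times a function of $R$. The symmetry $(x,p,r)\mapsto(tx,p/t,r/t)$, $t\in\R\setminus\{0\}$, shows that this function is a multiple of $R^k$ and, taking $t=-1$, that $X_1=0$. We define $b$ by writing the Hamiltonian of $X_2$ as $qbR^2J$.

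The parameter $\beta$ contributes the Hamiltonian $q\beta J$. The parameter $\varepsilon$ contributes the integral of the perturbation $\frac12\varepsilon\eta^2$ along the unperturbed ray, that is, $\frac12\varepsilon\sum_jt_j\eta_j^2$. On a chord along $e_1$ we have $t\eta^2=\ell\sigma^2/\gamma=-p_1^2/N$, and similarly along $e_2$. Summing over the $2q$ chords gives $-q\varepsilon|p'|^2/(4J\sin\frac\psi2)$. With $\varepsilon$ as in \eqref{eq:eps} and $\beta=\beta_2r^2$, the restricted map is therefore
\begin{equation}\label{eq:reduced}
\mathrm{id}+qr^2X_H+O(r^3),\qquad H=(\beta_2+bR^2)J+b\Bigl(\frac{p_R^2}{J}+\frac{J}{R^2}\Bigr).
\end{equation}

\emph{Step 4: fixed points.}
On $J=1$ the field $X_H$ is
\[
\dot R=2bp_R,\qquad \dot p_R=2b(R^{-3}-R),\qquad \dot\theta=\beta_2+b(R^2+R^{-2}-p_R^2).
\]
It vanishes at $R=1$, $p_R=0$, $\beta_2=-2b$, and its Jacobian in these three variables is invertible there. Truncate $V$, put $v=V+r^3\tilde v$, and divide the two groups of fixed point equations by $r^2$ and $r^3$. For fixed $\theta$, the implicit function theorem gives a unique solution $(R,p_R,\beta_2,\tilde v)$, smooth in $r$. The only division by a quantity depending on $f$ is by $b$. This gives the form of $\mu_k$. Its weight is $k$ because replacing $(f,r)$ by $(f_t,r/t)$ changes nothing.

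Outside a finite set of angles $\theta$, all limiting chords have positive length. By strict convexity the chords are then transversal and lie in $\Omega$. Since $\nn\cdot Q\xi$ changes sign at each reflection, all $t_j$ have the same sign. Changing the sign of all covectors if necessary, we obtain a closed ray.

In the variables $(\theta,R,p_R)$ and $v-V$,
\[
d\varphi=\begin{pmatrix}I+qr^2dX_H+O(r^3)&O(r)\\ O(r^3)&M+O(r)\end{pmatrix}.
\]
Its eigenvalues are $1+o(r^2)$, the pair $1\pm4iqbr^2+o(r^2)$, and small perturbations of the numbers in (G3). The first one is the only real one, so it equals $1/\mu$. The others have distinct arguments, so \eqref{eq:pair} forces each of them to have modulus $\mu^{-1/2}$. This proves the assertion about attraction.
\end{proof}

\subsection{The multiplier is nontrivial for a model surface}
Being algebraic, the definitions of $b$ and $\mu_k$ make sense for formal series $f$ with complex coefficients. All identities between power series in $r$ remain valid for them.

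\begin{lemma}\label{lem:model}
For $f=zw+cz^3+|x''|^2$ with $c\ne0$, we have $b\neq0$, and $\mu_q(f,\theta)$ is a nonzero trigonometric polynomial in $\theta$.
\end{lemma}

\begin{proof}
The set $\{v=0\}$ is invariant, so we may take $d=3$. By homogeneity we may take $c=\cos\frac\psi2$. Put $W=w+rcz^2$, so that $y=f_r=zW$.

\emph{Step 1: the value of $b$.}
Let $\beta=\varepsilon=0$. The $j$th chord preserves $y$ and $w+s_jz$, where $s_j=\exp((-1)^ji\psi/2)$. With $Z_j=z_j+z_{j+1}$ it follows that
\[
y=z_jz_{j+1}(s_j-rcZ_j),\qquad W_j+W_{j+1}=Z_j(s_j-rcZ_j).
\]
Let $S=z_0+\dots+z_{2q-1}$. The polygon closes up to $O(r^2)$. Summing over the indices $j$ of one parity, we therefore get $\sum Z_j=S+O(r^2)$ and $\sum Z_j^2=2qy/s_j+O(r)$. Comparing the second identity for the two parities gives $S=-2qrcy+O(r^2)$. The first identity now yields
\[
\log\frac{z_{2q}}{z_0}=\sum_j(-1)^j\log\Bigl(1-\frac{rcZ_j}{s_j}\Bigr)
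=qr^2c^2y\bigl(s_0^3-s_1^3-2(s_0-s_1)\bigr)+O(r^3).
\]
By \eqref{eq:reduced} this equals $iqr^2by+O(r^3)$. Hence
\begin{equation}\label{eq:b}
b=2c^2\sin\tfrac\psi2\,(2\cos\psi-1),
\end{equation}
which is not zero because $\omega$ is not a sixth root of unity.

\emph{Step 2: reduction to a planar billiard.}
Put
\begin{equation}\label{eq:taum}
\tau=\frac{\omega-1}{\omega+1}=i\tan\tfrac\psi2,\qquad m^2=-c^4(2\cos\psi-1).
\end{equation}
Given a function $p(\zeta)$ with $\zeta p=1+p_1\zeta+\dots+p_{q-1}\zeta^{q-1}$, define the power series $\zeta E$, $\zeta\kappa$ and $T$ by
\begin{equation}\label{eq:planar}
(1-2\zeta)E+\tau\kappa=p,\qquad E^2-\kappa^2=m^2,\qquad
T\,(1-2\zeta-\tau\zeta T)=(2+\tau T)E/\kappa,
\end{equation}
with $E/\kappa=1$ at $\zeta=0$. In Appendix~\ref{app:B} we show that, if $\mu_q$ is not a nonzero trigonometric polynomial, then $p_1,\dots,p_{q-1}\in\mathbb C$ can be chosen so that
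\begin{equation}\label{eq:HJ}
\log(1+\tau T)+\sum_{j<q}\frac{p_j\zeta^j}{j}\bigl((1+\tau T)^j-1\bigr)-\tau(2+\tau T)\frac{m^2\zeta}{\kappa}
=\mathrm{const}+O(\zeta^{q+1}).
\end{equation}

\emph{Step 3: equation \eqref{eq:HJ} has no solution.}
Let $\cO$ be the localization of $\mathbb Z[\omega]$ at the prime ideal $(1-\omega)$. Its maximal ideal is generated by $\tau$, and $\cO/\tau\cO=\mathbb F_q$. From $q=\prod_{j=1}^{q-1}(1-\omega^j)$ and Wilson's theorem, and from $4c^2=2+\omega+\omega^{-1}$, we obtain
\[
\tau^{q-1}/q\equiv-1,\qquad m^2\equiv-1\pmod\tau .
\]
If all $p_j$ lie in $\cO$, then so do the coefficients of $\zeta E$, $\zeta\kappa$ and $T$, because the Jacobian of \eqref{eq:planar} in these unknowns is a unit at $\zeta=0$. Furthermore, $p_j$ affects $T$ and $\zeta/\kappa$ only from the order $\zeta^{j+2}$ on. For $j<q$, the coefficient of $\zeta^j$ in \eqref{eq:HJ} thus shows inductively that $p_j(\omega^j-1)/j\in\tau\cO$. Hence $p_j\in\cO$.

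Write $T=T_0+T_1\zeta+\cdots$. Divide the nonconstant part of \eqref{eq:HJ} by $\tau$, and reduce it modulo $\tau$ and $\zeta^{q+1}$. Up to a constant, the logarithm is $\log(1+\tau\widetilde T)$ with $\widetilde T=(T-T_0)/(1+\tau T_0)$. Only the first and the $q$th term of its series survive the reduction. We get
\[
\zeta pT-T_1^q\zeta^q-2m^2\zeta/\kappa\equiv\mathrm{const}.
\]
By \eqref{eq:planar}, $p\equiv(1-2\zeta)E$ and $(1-2\zeta)T\equiv2E/\kappa=2+O(\zeta^2)$. Thus $T_1^q\equiv4^q\equiv4$ and $pT\equiv2E^2/\kappa$. The congruence becomes $\zeta\kappa\equiv1+2\zeta^q$. Consequently,
\[
\zeta E\equiv(1-\zeta^2+4\zeta^q)^{1/2}\equiv(1-\zeta^2)^{(q+1)/2}+2\zeta^q .
\]
The coefficient of $\zeta^q$ in $\zeta p\equiv(1-2\zeta)\zeta E$ is therefore $2-(-1)^{(q-1)/2}$, which is $1$ or $3$. But $\zeta p$ has degree less than $q$. Since $q>3$, this is a contradiction.
\end{proof}

\subsection{Main result -- higher dimensions}
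\begin{proof}[Proof of Theorem~\ref{th:high}]
Put $f^\alpha(x',x'')=f(e^{i\alpha}x',x'')$. Replacing $f$ by $f^\alpha$ is equivalent to rotating $A$. With $t=e^{i\alpha}$, the Taylor coefficient of a monomial $z^jw^l(x'')^\gamma$ of degree $n\ge3$ is multiplied by $t^{j-l}$. We have $j-l\le3(n-2)$, with equality only for $z^3$. Let $c\neq0$ be the coefficient in (G1), and let $f_c=zw+cz^3+|x''|^2$. Both $b(f^\alpha)$ and $\mu_q(f^\alpha,\theta)$ are rational functions of $t$, and their homogeneity gives
\[
t^{-6}b(f^\alpha)\to b(f_c),\qquad t^{-3q}\mu_q(f^\alpha,\theta)\to\mu_q(f_c,\theta)\qquad\text{as }t\to\infty .
\]
By Lemma~\ref{lem:model} we can fix an angle $\theta$, allowed in Lemma~\ref{lem:cap}, for which both limits are nonzero. Then $b(f^\alpha)$ and $\mu_q(f^\alpha,\theta)$ are nonzero for all small real $\alpha\neq0$. For such an $\alpha$ and all small $r>0$, the closed ray of Lemma~\ref{lem:cap} has $\mu\ne1$, and $\varepsilon\neq0$. Thus $Q$ is invertible and has an attracting closed ray.
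\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}
\emph{Part (a).} We recall the classical argument. Let $\Omega=\{F<0\}$ with $F$ quadratic, and let $\mathcal P_n$ be the polynomials of degree at most $n$. The map $\Delta:F\mathcal P_n\to\mathcal P_n$ is injective, hence bijective. Since $\nabla\cdot K\nabla$ maps $F\mathcal P_n$ into $\mathcal P_n$, the finite dimensional space $F\mathcal P_n$ is invariant under $\cT$. A function in $H_0^1(\Omega)$ that is $\cL$-orthogonal to all these spaces is $L^2$-orthogonal to all polynomials, and so it vanishes. This proves (a).

For the other parts, define
\[
\cU=\{K:\ K-\lambda I\text{ has an attracting closed ray for some }\lambda\}.
\]
This set is open, and by Lemma~\ref{lem:ac} each of its elements has the required spectral property.

\emph{Part (b).} For $d=2$, the set $\cU$ is nonempty by Theorem~\ref{th:plane}. For $d\ge3$ we use the Maschke--Pick--Berwald theorem \cite[Chapter~II]{NoS}: a connected hypersurface with nondegenerate second fundamental form and identically vanishing cubic form lies in a quadric.

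The set of boundary points with positive principal curvatures is open. It is nonempty, since it contains a point farthest from the origin. Suppose that one of its components contains no nonquadric point. Then it lies in an ellipsoid, an elliptic paraboloid or a two-sheeted hyperboloid. The curvatures remain positive on its closure, so the component is all of the connected boundary. By compactness, $\Omega$ is an ellipsoid. Otherwise Theorem~\ref{th:high} applies, and $\cU\ne\emptyset$.

\emph{Part (c).} Let $d\ge3$. By analyticity, no open piece of $\partial\Omega$ lies in one of these quadrics. The nonquadric points are therefore dense among the points with positive principal curvatures. By Sard's theorem, almost every supporting hyperplane touches $\partial\Omega$ at a point with positive principal curvatures. Hence the normals at nonquadric points are dense in the sphere. After a small perturbation, a given $K$ has simple eigenvalues, and the eigenvector of its second smallest eigenvalue $\lambda$ is such a normal. Theorem~\ref{th:high} with $Q_0=K-\lambda I$ shows that $K\in\overline{\cU}$.

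Let $d=2$. The boundary is now strictly convex. The inscribed parallelograms, parametrized by the direction and the length of one side, form a connected analytic surface, on which $\mu$ is analytic. By Theorem~\ref{th:plane}, $\mu\neq1$ on a dense subset. The direction of an angle bisector is continuous on this surface, and it takes every value as the side is turned. Its values on the set $\{\mu\neq1\}$ are therefore dense. If $K$ has distinct eigenvalues and $\lambda$ runs between them, the two ray directions of $K-\lambda I$ run through all pairs bisected by the eigenvectors of $K$. Thus $K\in\cU$ for a dense set of eigendirections. \qed

\section{Neumann boundary conditions}\label{sec:neumann}
Theorem~\ref{th:main} remains true, with the same set $\cU$, if $H^1_0(\Omega)$ in \eqref{eq:LA} is replaced by
\[
V=\Bigl\{v\in H^1(\Omega):\int_\Omega v=0\Bigr\}.
\]
The boundary condition in \eqref{eq:eigen} is then the natural one, $\nn\cdot Q\nabla u=0$.

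Lemma~\ref{lem:flux} holds with the dual of $V$ in place of $H^{-1}$, for smooth $u_N$ satisfying this condition. In Lemma~\ref{lem:ac}, replace the factor $-1$ at each reflection by the pseudodifferential operator that makes the incoming and outgoing conormal derivatives cancel. Its principal symbol is $+1$, because $\nn\cdot Q\xi$ changes sign. Correct $E$ so that $Ev$ and $Gv-GUv$ have the same conormal derivative. Since $[P,\rho]E_0\chi$ is smoothing near $\partial\Omega$, the operator $PG$ is bounded from $L^2(\partial\Omega)$ to the dual of $V$. The remaining steps are unchanged, which gives (b) and (c).

For (a), consider the map $v\mapsto(\Delta v,\nabla F\cdot\nabla v|_{\partial\Omega})$ from $\mathcal P_n$ to $\mathcal P_{n-2}\times\mathcal P_n|_{\partial\Omega}$. These spaces have equal dimensions, and the kernel consists of the constants. The range is therefore the hyperplane given by the divergence theorem. For $u\in\mathcal P_n$ it contains $(\nabla\cdot K\nabla u,\nabla F\cdot K\nabla u|_{\partial\Omega})$. Hence the spaces $\mathcal P_n\cap V$ are invariant under $\cT$, and their union is dense.

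\section{Open problems}\label{sec:open}
Theorem~\ref{th:main} lets the tensor vary. We do not know whether completeness of the eigenfunctions for a single anisotropic $K$ forces a smooth domain to be an ellipsoid. Without smoothness it does not, as a box with a diagonal tensor shows. We have also not treated nonconvex planar domains, or ellipsoids with cavities.

Lemma~\ref{lem:ac} does not exclude eigenvalues or singular continuous spectrum embedded in the absolutely continuous part. It is natural to ask whether, in an analytic domain other than an ellipsoid, \eqref{eq:eigen} has no nontrivial solution at all for a generic $K$. Finally, it would be interesting to see how the dichotomy appears in the eigenvectors of the discretized operators.

\appendix
\section{Technical details about the identities \eqref{eq:jets}}\label{app:A}
We work at $\sigma=0$. Write $\nu=C\nu(0)+S\nu'(0)$, so that $CS'-C'S=1$ and
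\[
C=1-\tfrac12\kappa\sigma^2-\tfrac16\kappa'\sigma^3+O(\sigma^4).
\]
The coordinates $X=\nu'(0)\cdot(x-x_+(0))$ and $Y=-\nu(0)\cdot x$ are as in Lemma~\ref{lem:family}. On the arc through $x_+$ we have $dX=C\,d\sigma/a$ and $dY=S\,d\sigma/a$. On the other arc the same holds with $-b$ in place of $a$. Write the arcs as $Y=\mathrm{const}+f_\pm(X)$ with $f_\pm(0)=0$. Both have the slope $m=S/C$, with $dm/d\sigma=C^{-2}$ and $\sigma=m-\frac13\kappa m^3+O(m^4)$. Thus $f_+''=a/C^3=\sum_ju_jm^j$, where
\[
u_0=a,\qquad u_1=a',\qquad u_2=\tfrac12(a''+3\kappa a),\qquad u_3=\tfrac16a'''+\tfrac76\kappa a'+\tfrac12\kappa'a .
\]
Solving $dm/dX=\sum_ju_jm^j$ gives $\log|f_+'/X|=\mathrm{const}+L_1X+L_2X^2+L_3X^3+O(X^4)$ with
\[
L_1=\tfrac12u_1,\qquad L_2=\tfrac1{24}u_1^2+\tfrac13u_0u_2,\qquad L_3=\tfrac16u_0u_1u_2+\tfrac14u_0^2u_3 .
\]
By Lemma~\ref{lem:family}(i), $f_-$ is even in a Morse coordinate for $f_+$. So $f_-$, and with it $\log|f_-'/f_+'|$, is a formal power series in $f_+=\frac12u_0X^2(1+\frac23L_1X+\cdots)$. Hence the two arcs have the same values of $L_1$ and of
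\[
L_3-\tfrac23L_1L_2=\tfrac1{36}(2u_0u_1u_2+9u_0^2u_3)-\tfrac1{72}u_1^3 .
\]
Substitution gives $2u_0u_1u_2+9u_0^2u_3=\mathcal E(a)$. Therefore $a'=-b'$ and $\mathcal E(a)=\mathcal E(-b)=-\mathcal E(b)$.

\section{Technical details about equation \eqref{eq:HJ} in the proof of Lemma~\ref{lem:model}}\label{app:B}
Here $d=3$, $f_r=zW$, $\varepsilon$ is given by \eqref{eq:eps}, and $\beta=\beta_2r^2$. We use the coordinates $(z,y,n,\nu)$ defined by
\[
p=n\,dz/z+\nu\,dy .
\]
The function $n$ is a constant multiple of $N$. Up to a constant factor it generates the rotations $(z,W)\mapsto(e^{it}z,e^{-it}W)$, which fix $y$, $n$ and $\nu$. At the limit point of Lemma~\ref{lem:cap} we have $p=d\theta$, that is,
\begin{equation}\label{eq:point}
z=e^{i\theta},\qquad y=1,\qquad \nu/n=-\tfrac12 .
\end{equation}
Call a formal series in $r$ \emph{admissible} if its $k$th coefficient contains only the modes $z^j$ with $|j|\le k$. Products and Poisson brackets of admissible series are admissible.

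\subsection*{The series $n\circ B$ is admissible}
Put $\pi=p/N$. Say that a series has type $e$ if its $k$th coefficient is a polynomial of degree at most $k+e$ in $(x,\pi)$. Thus $\varepsilon$, $\nabla^2f_r$ and $\nabla f_r$ have types $-2$, $0$ and $1$. Equations \eqref{eq:null} give
\[
\sigma=\pi_1+\tfrac12\varepsilon\pi_2\sigma^2,\qquad D=e_1-\tfrac12\varepsilon\sigma^2e_2 .
\]
By induction in \eqref{eq:chord}, $D$ and $h$ have type $0$, while $\sigma$, $\ell$, $\hat x$ and $\hat p/N$ have type $1$. Next, \eqref{eq:null} gives
\[
\gamma(N-\varepsilon\sigma p_2)=D\cdot\nabla f-\varepsilon\sigma=-\ell h .
\]
At the other end of the chord the same expression equals $\ell\hat h$, where $\hat h$ is defined like $h$ with the weight $t$ in place of $1-t$. Therefore
\[
\hat N/N=\varepsilon\sigma\hat p_2/N-(1-\varepsilon\sigma\pi_2)\hat h/h
\]
has type $0$ and constant term $-1$. Types are preserved by composition of chord maps and by the change from $(z,w)$ to $(z,W)$. So $(n\circ B)/n$ has type $0$, and it is admissible.

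\subsection*{An approximate first integral}
Write $B=B_0\circ\exp X_{\mathcal H}$, where $B_0$ is the rotation by $\psi$ and $\mathcal H=\sum_{k\ge1}r^k\mathcal H_k$ is homogeneous of degree one in $p$. The $k$th coefficient of $n\circ B$ is $\{\mathcal H_k,n\}$ plus iterated brackets of $n$ with the earlier $\mathcal H_j$. By induction, $\mathcal H$ is admissible.

Since $\omega^j\ne1$ for $0<|j|<q$, the Birkhoff normalization removes all nonzero modes up to the order $r^q$, except for $z^{\pm q}$ at the order $r^q$. Its generators are homogeneous and admissible. Transforming $n$ back, we obtain a homogeneous admissible series $I=n+O(r)$ with
\begin{equation}\label{eq:I}
I\circ B=I\bigl(1+r^q(\rho_+z^q+\rho_-z^{-q})\bigr)+O(r^{q+1}),
\end{equation}
where $\rho_\pm$ depend on $y$ and $\nu/n$. On the closed ray, $I\circ B^q=\mu I$. Hence $\mu_q=q(\rho_+e^{iq\theta}+\rho_-e^{-iq\theta})$, with $\rho_\pm$ evaluated at \eqref{eq:point}. It remains to derive \eqref{eq:HJ} from the assumption that this value of $\rho_+$ is zero.

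\subsection*{The highest modes}
In an admissible series we may substitute $z=\zeta/r$ and then put $r=0$. This retains the mode $z^k$ of the $k$th coefficient. Since $\mathcal H$ is admissible, so are $(z\circ B)/z$, $y\circ B$, $n\circ B$ and $\nu\circ B$. We can therefore pass to this limit in \eqref{eq:I}.

To identify the limit of $B$, note that by the bounds on the types the chord maps are power series in $(rx,r\pi,r)$. They converge near the origin, being solutions of nondegenerate polynomial equations. We may thus fix a small $\zeta\ne0$ and $\nu\neq0$, and let $r\to0$ in the ray equations. The points $rx_j$ tend to points of the curve $\zeta(w+c\zeta^2)=0$, where $w$ now denotes the limit of $rw$. They lie on the parabola for even $j$, and on the line $\zeta=0$ for odd $j$.

We have $p=\nu\,df_r+O(r)$, while $\sigma$ and $f_2$ have the exact order $1/r$. The formula $\eta=\sigma p_2/(1+\sigma f_2)$, which follows from \eqref{eq:null}, gives $\eta=\nu+O(r^2)$ and $k=O(r)$. The same holds on the next chord. So $\nu$ is constant in the limit. The limit of $k/r$, denoted again by $k$, satisfies $A(k)=4b\nu^2\sin\frac\psi2$. The chords are parallel to $Ak$, and a reflection preserves the restriction of $k$ to the curve. On the parabola this restriction is $p\,d\zeta$, with $p=n/\zeta$.

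In the coordinates $\zeta$ and $u=\zeta+w/c$, the parabola is $u=g(\zeta)=\zeta-\zeta^2$. For $k=E\,du+\tau\kappa\,d\zeta$ we find from \eqref{eq:A} that $A(k)=2\tau^2(E^2-\kappa^2)$. By homogeneity we may take $\nu=-\frac12$. Then \eqref{eq:b} gives $E^2-\kappa^2=m^2$, with $m^2$ as in \eqref{eq:taum}. The chord has the direction $(du,d\zeta)=(E,-\kappa/\tau)$, and the reflection at $\zeta=0$ changes the sign of $\kappa$. Hence the limit map $(\zeta,p)\mapsto(\hat\zeta,\hat p)$ is given by
\begin{equation}\label{eq:limit}
p=Eg'(\zeta)+\tau\kappa,\qquad \hat p=Eg'(\hat\zeta)-\tau\kappa,\qquad
\kappa\bigl(g(\hat\zeta)-g(\zeta)\bigr)=\tau E(\zeta+\hat\zeta).
\end{equation}
With $\hat\zeta=\zeta(1+\tau T)$, the first and the last equation are those in \eqref{eq:planar}. Since $E\,dE=\kappa\,d\kappa$, equations \eqref{eq:limit} imply
\begin{equation}\label{eq:action}
\hat p\,d\hat\zeta-p\,d\zeta
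=d\bigl[E(g(\hat\zeta)-g(\zeta))-\tau\kappa(\zeta+\hat\zeta)\bigr]
=d\bigl[\tau(\zeta+\hat\zeta)m^2/\kappa\bigr].
\end{equation}

\subsection*{The invariant curve}
Let $I_\infty=n+O(\zeta)$ be the limit of $I$. By \eqref{eq:I}, its coefficients of degree less than $q$, and also $\rho_+$, are determined recursively by the map \eqref{eq:limit}. They are therefore independent of $y$. Since $\omega^q=1$, we may discard the terms of $I_\infty$ of degree $q$ and higher.

Solve $I_\infty=1$ for $n=1+p_1\zeta+p_2\zeta^2+\cdots$. If $\rho_+$ vanishes at \eqref{eq:point}, this curve is invariant under \eqref{eq:limit} up to an error $O(\zeta^{q+1})$ in $n$. Integrating \eqref{eq:action} along it gives
\[
\log\frac{\hat\zeta}{\zeta}+\sum_{j\le q}\frac{p_j}{j}(\hat\zeta^j-\zeta^j)-\tau(\zeta+\hat\zeta)\frac{m^2}{\kappa}=\mathrm{const}+O(\zeta^{q+1}).
\]
Here $\hat\zeta^q-\zeta^q=O(\zeta^{q+1})$, and the coefficients $p_j$ with $j\ge q$ affect the remaining terms only at higher order. Omitting them gives \eqref{eq:HJ}.

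\end{document}
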